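\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\def\eps{\varepsilon}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\PP{\mathbb P}
\def\na{\nabla}
\def\pa{\partial}
\def\vphi{\varphi}
\def\oB{\overline B}
\def\oQ{\overline Q}
\def\supp{\operatorname{supp}}
\def\dist{\operatorname{dist}}
\def\Dent{{\sf Dent}}
\def\Bump{{\sf Bump}}
\def\Adv{{\sf Adv}}
\def\Rec{{\sf Rec}}
\def\X{{\sf X}}
\def\qed{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Random Homogenization of the One-Phase Free Boundary Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We homogenize the one-phase Bernoulli problem in a medium with Poisson distributed defects, in every dimension $n\geq2$. Two deterministic slopes, defined as critical values for an obstacle problem, bound the limits of all solutions and give the effective equations of the smallest and the largest one. They are the advancing and receding contact angles of the model.
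\end{abstract}

\section{Introduction}
Let $Q(x,\omega)$ be a stationary random function on $\RR^n$, $n\geq 2$, with values in an interval $[a,b]\subset(0,\infty)$. We consider the nonnegative solutions of the free boundary problem
\begin{equation}\label{eq:1}
\left\{
\begin{array}{ll}
\Delta u=0 & \mbox{ in } \{u>0\}\\[4pt]
|\na u|=Q(x/\eps,\omega) & \mbox{ on } \pa\{u>0\},
\end{array}\right.
\end{equation}
and we ask what their limits are as $\eps\to0$. The example to keep in mind is
\begin{equation}\label{eq:ex}
Q(x,\omega)=f\Big(\dist\Big(x,\bigcup_i (x_i+S_i)\Big)\Big),
\end{equation}
where the $x_i$ form a Poisson process, the $S_i$ are independent random shapes and $f$ is monotone.

Minimizers of the energy $\int|\na u|^2+Q(x/\eps)^21_{\{u>0\}}$ see only an average of the medium: their limits have slope $\oQ=(\mathbb E\,Q^2)^{1/2}$ on the free boundary. But (\ref{eq:1}) has no comparison principle, and it may have many other solutions, whose free boundaries are caught on the defects. One expects the limits to satisfy only
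$$Q_*(\nu)\leq|\na u|\leq Q^*(\nu)\quad\mbox{ on }\pa\{u>0\},$$
where $\nu$ is the inner normal and $[Q_*,Q^*]$ is called the pinning interval. One also expects the smallest and the largest solution to converge to solutions of
\begin{equation}\label{eq:H}
\left\{
\begin{array}{ll}
\Delta u=0 & \mbox{ in } \{u>0\}\\[4pt]
|\na u|=G(\nu) & \mbox{ on } \pa\{u>0\},
\end{array}\right.
\end{equation}
with $G=Q^*$ and $G=Q_*$ respectively.

For periodic $Q$, this question was studied by L.~Caffarelli and K.-A.~Lee \cite{CL}, I.~Kim \cite{K} and W.~Feldman \cite{F}; see also W.~Feldman and C.~Smart \cite{FS} for a lattice model, and L.~Caffarelli and A.~Mellet \cite{CMdrop} for capillary surfaces. The periodic theory rests on solutions that stay at bounded distance from a plane. The endpoints of the pinning interval may be discontinuous in $\nu$, and the description of the limits in \cite{F} is mostly confined to $n=2$.

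In random media, a time dependent version of (\ref{eq:1}) was homogenized for $n=1$ by L.~Caffarelli, K.-A.~Lee and A.~Mellet \cite{CLM}, and energy minimizing drops were studied by A.~Mellet and J.~Nolen \cite{MN}. For semilinear interface models with Poisson obstacles, pinning at small force is proved in \cite{DDS} and, with a fractional Laplacian, in \cite{DST}. To our knowledge, the existence of the pinning interval and the homogenization of the extremal solutions of (\ref{eq:1}) have remained open for random media in dimension $n\geq2$.

Here we prove both for a class of Poisson media that contains (\ref{eq:ex}), in every dimension and with no restriction on the density or the strength of the defects. In contrast with the periodic case, $Q_*$ and $Q^*$ are Lipschitz continuous. We also show that $Q_*<Q^*$ when the defects are sparse and strong.

The rest of this section describes the physical problem, the method and the notion of solution. The results are stated in Section \ref{sec:main}.

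\subsection{A drop on a dirty surface}
When $n=2$, the function $u$ is the height of a thin layer of liquid, $\{u>0\}$ is the wet region and $Q$ is the contact angle prescribed by the solid. On a real surface, the apparent angle of a spreading drop is larger than that of a retracting one. J.-F.~Joanny and P.-G.~de Gennes \cite{JdG} explained this hysteresis by the pinning of the contact line on sparse defects. A spreading drop stops at the smallest supersolution of (\ref{eq:1}) above its initial state, and a retracting drop stops at the largest subsolution below it. So $Q^*$ and $Q_*$ are the advancing and receding angles.

\subsection{An obstacle problem for the critical slopes}
A related construction appears in the work of L.~Caffarelli and A.~Mellet \cite{CM} on the fractional obstacle problem in a randomly perforated domain. Following L.~Caffarelli, P.~Souganidis and L.~Wang \cite{CSW}, they do not solve a cell problem. They take the smallest supersolution above a flat obstacle, and define the effective constant as the value of a parameter at which it detaches from the obstacle in large domains. They then glue local solutions into a large scale profile. We state the definition of our critical slopes in a similar form, with the obstacle $(p\cdot x)_+$ and the parameter $|p|$. The analogy is a natural one, since the linearization of (\ref{eq:1}) at a flat front is the half Laplacian.

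Two steps of \cite{CM} have no direct analogue, because moving the free boundary changes the coefficient that it sees. First, an obstacle with a small contact set cannot be removed by adding a small potential. We therefore replace the subadditive ergodic theorem by a counting argument. At a point where it is touched by a test function, a limit of supersolutions is flat at all small scales. This is so unlikely that it occurs nowhere, unless flat supersolutions with that slope exist with probability close to one.

Second, a flat corrector cannot be added to a curved test function. We bend it instead by a M\"obius transformation, which preserves harmonic functions and maps a Poisson process to another one. This plays the role of the statistical tilt symmetry of the physics literature \cite{NF}. Conformal changes of a Poisson model appear, for another purpose, in \cite{BS}. The passage from one large scale to all scales is a renormalization of a kind familiar in percolation, which was used for interfaces in \cite{BT}.

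\subsection{Viscosity formulation}
All sub- and supersolutions are continuous and nonnegative, and test functions $\vphi$ are $C^2$. We write $t_+=\max(t,0)$, $t_-=(-t)_+$ and $\hat p=p/|p|$.

A function $u$ is a {\em supersolution} of (\ref{eq:1}) in an open set $U$ if, whenever $u-\vphi$ has a local minimum at $x_0$ and $\Delta\vphi(x_0)>0$, we have
$$u(x_0)=0\quad\mbox{ and }\quad|\na\vphi(x_0)|\leq Q(x_0/\eps).$$
Let $E\supset\supp u$ be closed in $U$. The pair $(u,E)$ is a {\em subsolution} if, whenever the restriction of $u-\vphi$ to $E$ has a local maximum at $x_0\in E$ and $\Delta\vphi(x_0)<0$, we have
$$u(x_0)=0\quad\mbox{ and }\quad|\na\vphi(x_0)|\geq Q(x_0/\eps).$$
We call $u$ a subsolution if $(u,\supp u)$ is one, and a solution if it is also a supersolution. For (\ref{eq:H}), we replace $Q(x_0/\eps)$ by $G(\hat p)$ with $p=\na\vphi(x_0)$. When $p=0$, the first inequality is considered true and the second false.

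We will use the following elementary facts. A subsolution is subharmonic, and a supersolution is superharmonic where it is positive. The minimum of two supersolutions is a supersolution, and the maximum of two subsolutions is a subsolution. If $\Delta\vphi\leq0$ in $\{\vphi>0\}$ and $|\na\vphi|\leq Q(\cdot/\eps)$ on $\{\vphi=0\}$, then $\vphi_+$ is a supersolution, and the reverse inequalities give a subsolution. Both notions are stable under locally uniform convergence, provided that we take for $E$ the set $\limsup E_j$ of limit points of sequences $x_j\in E_j$. This is the usual reason for carrying the set $E$ along.

A supersolution $u$ is {\em locally minimal} if no other supersolution $w\leq u$ agrees with $u$ outside a closed ball contained in $U$. {\em Locally maximal} subsolutions are defined in the same way.

The next two lemmas are versions of results of L.~Caffarelli (see \cite{CS}, Chapter~6 and Lemma~11.17). They are proved in the Appendix in the form that we need.

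\begin{lemma}\label{lem:obs}
Let $g\geq0$ be continuous in $U$.

(i) If $g$ is subharmonic and lies below some supersolution, there is a smallest supersolution $u\geq g$. If $g$ is a subsolution, then $u$ is a solution.

(ii) If $g$ is $M$-Lipschitz and superharmonic in $\{g>0\}$, there is a largest subsolution $u\leq g$.

In both cases $u$ is locally Lipschitz, harmonic in $\{u>0\}$, and, with $M=0$ in case (i),
\begin{equation}\label{eq:lip}
|\na u(x)|\leq C(n)\Big(b+M+\frac{u(x)}{\dist(x,\pa U)}\Big).
\end{equation}
\end{lemma}

\begin{lemma}\label{lem:lin}
Let $u\geq0$ be Lipschitz near $0$ and harmonic in $\{u>0\}$, with $u(0)=0$. Let $B$ be an open ball with $0\in\pa B$.

(i) If $u>0$ in $B$ and $\nu$ is the inner normal of $B$ at $0$, then $u(x)=\alpha\, x\cdot\nu+o(|x|)$ in $\{x\cdot\nu\geq0\}$, for some $\alpha\geq0$.

(ii) If $u=0$ in $B$ and $\nu$ is the outer normal of $B$ at $0$, then $u(x)=\alpha(x\cdot\nu)_++o(|x|)$, for some $\alpha\geq0$.
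\end{lemma}

\section{Assumptions and Main result}\label{sec:main}
\subsection{The coefficient $Q$}
Let $\omega=\{(x_i,m_i)\}$ consist of a Poisson process $\{x_i\}$ in $\RR^n$ of intensity $\lambda>0$, with independent and identically distributed marks $m_i$. We set
$$Q(x,\omega)=q\big(\{(x_i-x,m_i)\}\big),$$
where $q$ is a measurable function with the following properties.
\medskip

\noindent{\bf Assumption 1:} {\it We have $0<a\leq q\leq b$, and $q$ depends only on the marked points that lie in $B_1$. It is either nondecreasing or nonincreasing under the addition of points.}
\medskip

\noindent{\bf Assumption 2:} {\it If every point is moved by at most $r$ and keeps its mark, then $q$ changes by at most $C_q\,r$.}
\medskip

In particular $Q$ is Lipschitz in $x$. Both assumptions hold for (\ref{eq:ex}) if the $S_i$ are compact subsets of $\oB_{1/2}$ and $f$ is positive, Lipschitz, monotone, and constant on $[1/2,\infty]$. The law of the shapes need not be isotropic.

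Being a sub- or supersolution can be tested with countably many polynomials and balls, so it is a Borel condition on $(u,Q)$. The events below that assert or deny the existence of such a function are therefore analytic sets or their complements. They are measurable once $\PP$ is completed.

\subsection{Main result}
\begin{theorem}\label{thm:1}
Under Assumptions {\bf 1} and {\bf 2}, there are deterministic Lipschitz functions $Q_*$ and $Q^*$ on the unit sphere, with
\begin{equation}\label{eq:bounds}
a\leq Q_*\leq\oQ\leq Q^*\leq b,
\end{equation}
such that the following holds almost surely. Let $U$ be open, let $\eps_j\to0$, let $u_j\to u$ locally uniformly in $U$, and let $E=\limsup\supp u_j$.

(i) If each $u_j$ is a supersolution of (\ref{eq:1}) with $\eps=\eps_j$, then $u$ is a supersolution of (\ref{eq:H}) with $G=Q^*$. If the $u_j$ are also locally minimal, then $(u,E)$ is a subsolution of the same problem.

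(ii) If each $u_j$ is a subsolution of (\ref{eq:1}) with $\eps=\eps_j$, then $(u,E)$ is a subsolution of (\ref{eq:H}) with $G=Q_*$. If the $u_j$ are also locally maximal, then $u$ is a supersolution of the same problem.

(iii) Conversely, let $\vphi\in C^3(U)$ be harmonic in $\{\vphi>0\}$, with $Q_*(\nu)<|\na\vphi|<Q^*(\nu)$ on $\{\vphi=0\}$. Then in every open set $U'\Subset U$ there are solutions of (\ref{eq:1}) that converge uniformly to $\vphi_+$ as $\eps\to0$.
\end{theorem}

If the law of $Q$ is invariant under rotations, then $Q_*$ and $Q^*$ are constants.

When (\ref{eq:H}) has a unique solution, the theorem gives the convergence of the whole family. The classical case is the exterior problem. Let $K$ be the closure of a bounded $C^2$ domain that contains $0$, and assume that $K$ lies in the interior of $tK$ for all $t>1$. Let $u^\eps$ be the infimum of the supersolutions $w$ of (\ref{eq:1}) in $\RR^n\setminus K$ with $\liminf w\geq1$ on $\pa K$. Let $v^\eps$ be the supremum of the subsolutions $w\leq1$ in $\RR^n\setminus K$ with bounded support. We extend both by $1$ in $K$.

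\begin{corollary}\label{cor:1}
Almost surely, $u^\eps$ and $v^\eps$ converge uniformly, and their supports converge in Hausdorff distance. The limits are deterministic. They are the unique locally Lipschitz solutions of (\ref{eq:H}) in $\RR^n\setminus K$ with bounded support and boundary value $1$, for $G=Q^*$ and $G=Q_*$ respectively.
\end{corollary}

The next result shows that hysteresis does occur.

\begin{theorem}\label{thm:2}
Let $q_0=q(\emptyset)$. For every $\delta>0$ there is $\lambda_0>0$, depending only on $n$ and $\delta$, such that $\lambda\leq\lambda_0$ implies
$$Q_*\leq(1+\delta)q_0\quad\mbox{ and }\quad Q^*\geq(1-\delta)q_0 .$$
\end{theorem}

For instance, take $S_i=\oB_{1/2}$ in (\ref{eq:ex}), with $f$ decreasing from $b$ to $a$ and $\lambda$ small. Then $Q_*\leq2a$ whatever the value of $b$, while $Q^*\geq\oQ\geq b\,(1-e^{-\lambda|B_{1/2}|})^{1/2}$. So $Q^*/Q_*\to\infty$ as $b\to\infty$.
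\medskip

The proofs use four local properties of the medium, which take the place of a corrector. Given $y\in\RR^n$, a unit vector $\nu$, and numbers $\beta>0$, $\ell>0$, $0<\eta<1/4$, set
$$P^\pm(x)=\beta\big((x-y)\cdot\nu\pm\eta\ell\big)_+ .$$
In the following list, all balls are centered at $y$, and sub- and supersolutions are those of (\ref{eq:1}) in $B_\ell$.
\begin{itemize}
\item[] $\Dent$: some supersolution $w$ has $w\geq P^+$ in $B_\ell\setminus B_{\ell/2}$ and $w=0$ in $B_{\eta\ell}$.
\item[] $\Bump$: some subsolution $w$ has $w\leq P^-$ in $B_\ell\setminus B_{\ell/2}$ and $w>0$ in $B_{\eta\ell}$.
\item[] $\Rec$ (receding): every subsolution $u\leq P^+$ vanishes in $B_{\eta\ell}$.
\item[] $\Adv$ (advancing): every supersolution $u\geq P^-$ is positive in $B_{\eta\ell}$.
\end{itemize}
We write $\X(y,\nu,\beta,\ell,\eta)$ for any one of them, and we attach to it the sign
$$s=+1\ \mbox{ for $\Dent$ and $\Rec$},\qquad s=-1\ \mbox{ for $\Bump$ and $\Adv$}.$$
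Each property is preserved when $\eta$ or $s\beta$ decreases. Moreover
\begin{equation}\label{eq:dir}
\X(y,e,\beta,\ell,\eta)\ \Longrightarrow\ \X(y,\nu,\beta,\ell,\eta/2)\qquad\mbox{ if }|\nu-e|\leq\eta/2 .
\end{equation}

We say that a zero $x$ of a function $\vphi$ is {\em covered by $\X$ at scale $\ell$} if some $\X(y,\nu,\beta,\ell',\eta)$ holds with $\ell'\leq\ell$, $x\in B_{\eta\ell'}(y)$ and, in $B_{\ell'}(y)$,
$$\vphi_+\leq P^+\ \mbox{ if }s=1,\qquad \vphi_+\geq P^-\ \mbox{ if }s=-1 .$$
Note that $B_{\ell'}(y)\subset B_{2\ell}(x)$. All the probabilistic information that we need is contained in the next statement.

\begin{proposition}\label{prop:1}
There are Lipschitz functions $Q_*$ and $Q^*$ satisfying (\ref{eq:bounds}) with the following property. Define subsets of $\RR^n\setminus\{0\}$ by
$$
\begin{array}{ll}
\mathcal O_\Dent=\{|p|<Q^*(\hat p)\},\qquad&\mathcal O_\Adv=\{|p|>Q^*(\hat p)\},\\[4pt]
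\mathcal O_\Rec=\{|p|<Q_*(\hat p)\},&\mathcal O_\Bump=\{|p|>Q_*(\hat p)\}.
\end{array}
$$
Almost surely, for each $\X$, each compact set $\mathcal K\subset\mathcal O_\X$ and each $M\geq1$, the following holds for all small $\eps$:
\begin{equation}\label{eq:cover}
\left\{\begin{array}{l}
\mbox{if $|x|\leq M$, $\vphi(x)=0$, $\na\vphi(x)\in\mathcal K$ and $|D^2\vphi|\leq M$ in $B_{2/M}(x)$,}\\[3pt]
\mbox{then $x$ is covered by $\X$ at scale $1/M$.}
\end{array}\right.
\end{equation}
\end{proposition}

Section \ref{sec:thm} derives Theorem \ref{thm:1} and its corollary from this proposition. The slopes are constructed in Section \ref{sec:crit}. Proposition \ref{prop:1} and Theorem \ref{thm:2} are proved in Section \ref{sec:ren}.

\subsection{Related problems}
The Poisson law, the monotonicity of $q$ and Assumption {\bf 2} enter only through Lemma \ref{lem:conf}. The rest of the proof of Theorem \ref{thm:1} needs only a stationary Lipschitz field with values in $[a,b]$ and a finite range of dependence. We do not know whether the theorem holds for all such fields. We obtain no rate of convergence, and we do not decide whether $Q_*<Q^*$ for weak defects.

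\section{Proof of Theorem \ref{thm:1}}\label{sec:thm}
The theorem follows from Proposition \ref{prop:1} and two deterministic lemmas. The first glues local solutions along the free boundary of a test function. The second allows a test function to slide through the medium.

\begin{lemma}\label{lem:glue}
Let $U'\Subset U$ and $2\ell<\dist(U',\pa U)$. Let $\vphi\in C^2(U)$ satisfy $|\na\vphi|\leq\Lambda$, and $s\Delta\vphi\leq0$ in $\{\vphi>0\}$. Assume that every zero of $\vphi$ in $\overline{U'}$ is covered at scale $\ell$ by $\Dent$ (if $s=1$) or by $\Bump$ (if $s=-1$). Then there is a supersolution (if $s=1$) or a subsolution (if $s=-1$) $w$ in $U'$ with
$$(\vphi-4\Lambda\ell)_+\leq w\leq(\vphi+4\Lambda\ell)_+ .$$
\end{lemma}

\begin{lemma}\label{lem:slide}
Let $B_r\subset B_R$ be concentric balls with $R-r>2\ell$, and let $\vphi_t$, $t_0\leq t\leq t_1$, be a continuous family in $C^2(\oB_R)$ with $s\Delta\vphi_t<0$.
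\begin{itemize}
\item If $s=1$, let $u$ be a subsolution near $\oB_R$ and let $Z=\supp u\cap\oB_R$. Assume that every zero of $\vphi_t$ in $B_r$ is covered by $\Rec$ at scale $\ell$ or has $|\na\vphi_t|<a$.
\item If $s=-1$, let $u$ be a supersolution near $\oB_R$ and let $Z=\oB_R$. Assume that every zero of $\vphi_t$ in $B_r$ is covered by $\Adv$ at scale $\ell$ or has $|\na\vphi_t|>b$.
\end{itemize}
If the inequality $s(\vphi_t-u)>0$ holds in $Z$ for $t=t_0$, and in $Z\setminus B_r$ for all $t$, then it holds in $Z$ for all $t$.
\end{lemma}

\noindent{\bf Proof of Theorem \ref{thm:1}:} We fix $\omega$ for which the conclusion of Proposition \ref{prop:1} holds. In the first two steps, balls are centered at $x_0$.
\medskip

\noindent{\bf Step 1:} Assume either that the $u_j$ are supersolutions and $G=Q^*$, or that they are locally maximal subsolutions and $G=Q_*$. Suppose that $u$ is not a supersolution of (\ref{eq:H}). Then some $\vphi$ with $\Delta\vphi(x_0)>0$ touches $u$ from below at $x_0$, and either $\vphi(x_0)>0$ or $\na\vphi(x_0)\in\{|p|>G(\hat p)\}$. Subtracting $|x-x_0|^4$, we make the contact strict. We choose $r$ so that these strict inequalities persist in $\oB_{3r}\subset U$. For $\gamma>0$ small and $j$ large,
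$$\vphi-\gamma<u_j\ \mbox{ in }\oB_{2r},\qquad\vphi+2\gamma<u_j\ \mbox{ in }\oB_{2r}\setminus B_r .$$
For $|t|\leq\gamma$, the zeros of $\vphi+t$ in $\oB_{2r}$, if there are any, are covered by $\Adv$ in the first case and by $\Bump$ in the second. The scale is as small as we like once $j$ is large.

In the first case, Lemma \ref{lem:slide} gives $u_j(x_0)>\vphi(x_0)+\gamma$. In the second, Lemma \ref{lem:glue} gives a subsolution $w_j$ in $B_{2r}$ with $(\vphi+\gamma/2)_+\leq w_j\leq(\vphi+2\gamma)_+$. Since $\max(u_j,w_j)=u_j$ outside $B_r$, maximality yields $u_j(x_0)\geq\vphi(x_0)+\gamma/2$. Both conclusions contradict $u_j(x_0)\to\vphi(x_0)$.
\medskip

\noindent{\bf Step 2:} Assume either that the $u_j$ are subsolutions and $G=Q_*$, or that they are locally minimal supersolutions and $G=Q^*$. Suppose that $(u,E)$ is not a subsolution. We then find $\vphi$ that touches $u$ strictly from above on $E$ at $x_0\in E$, and $r>0$, such that $\Delta\vphi<0$ in $\oB_{3r}$ and one of the following holds throughout $\oB_{3r}$:
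$$\vphi>0,\qquad|\na\vphi|<a,\qquad\na\vphi\in\{0<|p|<G(\hat p)\}.$$
For $\gamma$ small and $j$ large,
$$u_j<\vphi+\gamma\ \mbox{ in }\supp u_j\cap\oB_{2r},\qquad u_j<\vphi-2\gamma\ \mbox{ in }\supp u_j\cap(\oB_{2r}\setminus B_r).$$
In the first case we apply Lemma \ref{lem:slide} to $\vphi-t$, $|t|\leq\gamma$. In the second case there is a supersolution $w_j$ in $B_{2r}$ with $(\vphi-2\gamma)_+\leq w_j\leq(\vphi-\gamma/2)_+$. It is $(\vphi-\gamma)_+$ under the first two alternatives, and it is given by Lemma \ref{lem:glue} under the third. Minimality then yields $u_j\leq w_j$.

So in both cases $u_j\leq(\vphi-\gamma/2)_+$ in $B_{2r}$. This is absurd if $u(x_0)>0$. If $u(x_0)=0$, it shows that the $u_j$ vanish in a fixed neighborhood of $x_0$, which contradicts $x_0\in E$. This proves (i) and (ii).
\medskip

\noindent{\bf Step 3:} Let $\vphi$ be as in (iii). Shrinking $U$, we may assume that $|\Delta\vphi|\leq C\vphi_-$ and $|\na\vphi|\geq a/2$ where $|\vphi|$ is small. For $A$ large and $\gamma$ small, the function $\vphi-A\vphi_-^3+\gamma$ is then superharmonic where it is positive, while $\vphi-\gamma$ is harmonic where it is positive. At the zeros of both, the gradient stays in a compact subset of $\mathcal O_\Dent\cap\mathcal O_\Bump$. For small $\eps$, Lemma \ref{lem:glue} thus gives a subsolution $w^-$ and a supersolution $w^+$ in $U'$ with
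$$(\vphi-2\gamma)_+\leq w^-\leq\vphi_+\leq w^+\leq(\vphi+2\gamma)_+ .$$
By Lemma \ref{lem:obs} (i) there is a solution between $w^-$ and $w^+$. We conclude by letting $\gamma$ tend to zero slowly with $\eps$.\qed

\noindent{\bf Proof of Lemma \ref{lem:glue}:} Finitely many of the balls $B_{\eta_i\ell_i}(y_i)$ cover the zeros of $\vphi$ in $\overline{U'}$. Let $w_i$ be the corresponding functions, defined in $B_{\ell_i}(y_i)$. In these larger balls we have $|\vphi|\leq2\Lambda\ell$.

If $s=1$, let $w(x)$ be the minimum of $\vphi_+(x)$ and of those $w_i(x)$ that are defined. Since $w_i\geq\vphi_+$ outside $B_{\ell_i/2}(y_i)$, near any point $w$ is the minimum of $\vphi_+$ and of some $w_i$ that are defined in a full neighborhood. So $w$ is a supersolution away from $\{\vphi=0\}$. Near a zero of $\vphi$ in $U'$ it vanishes identically. The bounds hold because $0\leq w\leq\vphi_+$, and $w=\vphi_+$ outside the balls.

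If $s=-1$, we take the maximum instead. As before, $w$ is a subsolution away from $\{\vphi=0\}$. Near a zero of $\vphi$ it is positive and is a maximum of subharmonic functions, so it is a subsolution there too. The maximum principle gives $w_i\leq\sup_{B_{\ell_i}(y_i)}\vphi_+\leq2\Lambda\ell$, and the bounds follow.\qed

\noindent{\bf Proof of Lemma \ref{lem:slide}:} Otherwise, let $t$ be the first time at which the inequality fails. Then $s(\vphi_t-u)\geq0$ in $Z$, with equality at some $x\in Z\cap B_r$. By the definition of sub- and supersolutions, $\vphi_t(x)=u(x)=0$, and the alternative involving $|\na\vphi_t|$ is excluded. So $x$ is covered. If $s=1$, we have $u\leq(\vphi_t)_+\leq P^+$, so $u$ vanishes near $x\in\supp u$. If $s=-1$, we have $u\geq(\vphi_t)_+\geq P^-$, so $u(x)>0$. Both are absurd.\qed

For the corollary we use the classical comparison by dilation.

\begin{lemma}\label{lem:comp}
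Let $G$ be positive and continuous. Let $u,v:\RR^n\to[0,1]$ be continuous and equal to $1$ in $K$. Assume that, outside $K$, they are locally Lipschitz and harmonic where positive. If $v$ is a supersolution and $(u,E)$ is a subsolution of (\ref{eq:H}) outside $K$, with $E\supset\supp u$ compact, then $u\leq v$ and $E\subset\supp v$.
\end{lemma}
{\bf Proof:} Fix $1<\mu<t_0$ and $r>0$ with $K+\oB_r\subset t_0K$, and let $V_t=\mu v(\cdot/t)$. We claim that for all $t\geq t_0$,
\begin{equation}\label{eq:sep}
u(y)<V_t(z)\quad\mbox{ whenever }y\in E,\ |y-z|\leq r .
\end{equation}
The lemma then follows as $t_0\to1$. The claim holds for large $t$. Let $t\geq t_0$ be the largest value at which it fails, and write $V=V_t$. The weak inequality holds, with equality at some pair $(y,z)$. We have $y\notin K$, since $V=\mu$ in $K+\oB_r$.

Suppose that $u(y)>0$. The function $V$ is superharmonic in all of $\{V>0\}$. By the strong maximum principle, $V(\cdot+z-y)=u$ in the component of $\{u>0\}\setminus K$ that contains $y$. The boundary of this component meets $K$, where the equality is false.

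Hence $u(y)=V(z)=0$. Using (\ref{eq:sep}) for slightly larger $t$, we see that $V>0$ in $E+B_r$. So $|y-z|=r$, $V>0$ in $B_r(y)$, and $E\cap B_r(z)=\emptyset$. With $\nu=(y-z)/r$, Lemma \ref{lem:lin} gives a slope $\alpha$ for $u$ at $y$ and a slope $\beta$ for $V$ at $z$, and $\alpha\leq\beta$.

A blow-up limit of $(u,E)$ at $y$ is a subsolution $(\alpha(x\cdot\nu)_+,E_0)$ with $0\in E_0\subset\{x\cdot\nu\geq0\}$. Testing it with $\alpha'x\cdot\nu-(x\cdot\nu)^2$ for $\alpha'>\alpha$, we get $\alpha\geq G(\nu)$. Testing a blow-up limit of $V$ at $z$ with $\beta'x\cdot\nu+(x\cdot\nu)^2$ for $0<\beta'<\beta$, we get $\beta\leq\mu G(\nu)/t<G(\nu)$. This is a contradiction.\qed

\noindent{\bf Proof of Corollary \ref{cor:1}:} We first find barriers that do not depend on $\eps$. Let $r$ be the radius of the interior ball condition for $K$. For $B_r(z)\subset K$, set $\vphi_z=1-A+A(r/|x-z|)^n$. Then $\Delta\vphi_z>0$, and for $A$ large, $|\na\vphi_z|>b$ where $\vphi_z\geq0$. So $(\vphi_z)_+$ is admissible in the definition of $v^\eps$. If $w$ is admissible for $u^\eps$, then $w-\vphi_z$ cannot have a negative minimum. Hence $w$ and $v^\eps$ lie above $g_1=\sup_z(\vphi_z)_+$, which is Lipschitz and subharmonic outside $K$ and equals $1$ on $\pa K$.

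Next, choose $R>3/a$ with $K\subset B_R$, and let $g_2=\min\big(1,(2-|x|^2/R^2)_+\big)$. It is admissible for $u^\eps$. Every $w$ admissible for $v^\eps$ lies below $g_2$, because $2-|x|^2/\rho^2$ cannot touch $w$ on its support as $\rho$ decreases from $\infty$ to $R$.

Thus $u^\eps$ is the smallest supersolution above $g_1$, and $v^\eps$ is the largest subsolution below $g_2$. Both lie between $g_1$ and $g_2$. By their definition they are locally minimal and locally maximal respectively, and by Lemma \ref{lem:obs} they are equicontinuous. Theorem \ref{thm:1} shows that every subsequential limit $(u,E)$ is both a subsolution and a supersolution of the corresponding problem (\ref{eq:H}). By Lemma \ref{lem:comp}, this limit is unique and $E=\supp u$.\qed

\section{The critical slopes}\label{sec:crit}
\subsection{Notations and scheme of the proof}
The four properties, and the notion of covering, are invariant under the scaling $u\mapsto\eps u(\cdot/\eps)$. From now on we take $\eps=1$ unless we say otherwise. The parameter $\theta>0$ is always small.

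\subsubsection{The obstacle problem}
For $p\neq0$, let $F^+(p,\ell,\eta)$ be the event that the smallest supersolution in $B_\ell$ above $(p\cdot x-\eta\ell)_+$ stays below $(p\cdot x+\eta\ell)_+$. Equivalently, some supersolution $w$ satisfies
\begin{equation}\label{eq:flat}
(p\cdot x-\eta\ell)_+\leq w\leq(p\cdot x+\eta\ell)_+\quad\mbox{ in }B_\ell .
\end{equation}
Let $F^-(p,\ell,\eta)$ be the event that some subsolution satisfies (\ref{eq:flat}). We set
$$\mathcal A^\pm=\Big\{p\neq0\,;\ \limsup_{\ell\to\infty}\PP\big(F^\pm(p,\ell,\eta)\big)=1\mbox{ for every }\eta>0\Big\},$$
and we define the critical slopes by
$$Q^*(e)=\sup\{\alpha>0\,;\ \alpha e\in\mathcal A^+\},\qquad Q_*(e)=\inf\{\alpha>0\,;\ \alpha e\in\mathcal A^-\}.$$
This section proves the following statement, which concerns only a sequence of scales.

\begin{proposition}\label{prop:aux}
The functions $Q_*$ and $Q^*$ are Lipschitz and satisfy (\ref{eq:bounds}). For each property $\X$ and each $\beta e\in\mathcal O_\X$, with $\beta>0$ and $|e|=1$, there is $\eta>0$ such that
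\begin{equation}\label{eq:aux}
\limsup_{\ell\to\infty}\PP\big(\X(0,e,\beta,\ell,\eta)\big)=1 .
\end{equation}
\end{proposition}

\subsubsection{Curved profiles}
Given $e$ and $s$, we write $x_n=x\cdot e$ and $x'=x-x_ne$. For $-\theta\leq t\leq\theta/10$, let
$$\psi_t(x)=x_n+s\big(\theta|x|^2-(n+1)\theta x_n^2-t\big).$$
Then $s\Delta\psi_t=-2\theta$, and $\na\psi_t=e+O(\theta)$ in $B_4$. More generally, we call $\psi$ a {\em profile of height $t$} if, for a constant $C$ independent of $\theta$,
$$-(n+1)\theta x_n^2-C\theta^2\leq s(\psi-x_n)-\theta|x|^2+t\leq C\theta^2\quad\mbox{ in }\oB_1 .$$

\begin{lemma}\label{lem:prof}
Let $\psi$ be a profile of height $t\in[-\theta,\theta/10]$, and let $\eta=\theta/32$, $C_0=4(n+1)$.

(i) Let $x\in\oB_1$, and assume that $|x|\geq1/2$ or that $t=-\theta$. Then
$$
\begin{array}{llll}
\mbox{for }s=1:&x_n+\eta\geq0&\Longrightarrow&\psi(x)>(1-C_0\theta)(x_n+\eta),\\[3pt]
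\mbox{for }s=-1:&\psi(x)\geq0&\Longrightarrow&\psi(x)<(1+C_0\theta)(x_n-\eta).
\end{array}
$$

(ii) If $t\geq\theta/16$, then $s\psi<0$ in $\oB_\eta$.
\end{lemma}
{\bf Proof:} In case (i) we have $s(\psi-x_n)\geq\theta/8-(n+1)\theta x_n^2$. With $Y=x_n+s\eta$ we have $x_n^2\leq4|Y|+\theta^2$. Hence $s(\psi-Y)>-C_0\theta|Y|$, which gives both implications. In case (ii), $s\psi\leq\eta-t+O(\theta^2)<0$.\qed

Let us apply Lemma \ref{lem:slide} in $B_{\ell/2}\subset B_{3\ell/4}$ to the family
\begin{equation}\label{eq:Phi}
\Phi_t(x)=\frac{\beta}{1-sC_0\theta}\,\ell\,\psi_t(x/\ell),\qquad-\theta\leq t\leq\theta/16,
\end{equation}
using only the alternative that involves the gradient. By Lemma \ref{lem:prof} we obtain, for all $\omega$ and $\ell$, and with $\eta=\theta/32$:
\begin{equation}\label{eq:sure}
\mbox{$\Rec$ holds if }\beta\leq(1-C\theta)a,\qquad\mbox{$\Adv$ holds if }\beta\geq(1+C\theta)b .
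\end{equation}

\subsection{Proof of the bounds (\ref{eq:bounds})}
By (\ref{eq:sure}), the event $F^+(p,\ell,\eta)$ is empty if $|p|>b$ and $\eta$ is small. The same is true of $F^-$ if $|p|<a$. It remains to show that $\oQ e\in\mathcal A^+\cap\mathcal A^-$.

Let $u_L$ minimize $\int_{B_1}|\na u|^2+Q(Lx)^21_{\{u>0\}}$ with boundary values $u_0=\oQ(x\cdot e)_+$. We use the following classical facts (see \cite{AC,V}). The function $u_L$ is a viscosity solution of (\ref{eq:1}) with $\eps=1/L$. It is locally Lipschitz, and $\sup_{B_r(x)}u_L\geq cr$ when $x\in\supp u_L$ and $B_r(x)\subset B_1$. The constants in these estimates do not depend on $L$.

By the ergodic theorem, $Q(Lx)^2$ converges weakly to $\oQ^2$ almost surely. If $u_L\rightharpoonup u$ in $H^1$ along a subsequence, then $|\{u>0,\,u_L=0\}|\to0$, and so
$$\int_{B_1}|\na u|^2+\oQ^21_{\{u>0\}}\leq\int_{B_1}|\na u_0|^2+\oQ^21_{\{u_0>0\}}=2\oQ\int_{B_1}\pa_eu_0=2\oQ\int_{B_1}\pa_eu .$$
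This forces $\na u=\oQ e\,1_{\{u>0\}}$. So $u$ depends only on $x\cdot e$, and $u=u_0$. The two uniform estimates now give the locally uniform convergence of $u_L$ and of its support. Hence, almost surely, $F^\pm(\oQ e,L/2,\eta)$ holds for all large $L$.\qed

\subsection{Bending a flat solution}
In this subsection the constants may depend on $n$, $a$, $b$ and $C_q$.

\begin{lemma}\label{lem:conf}
Let $\ell\geq2$, $s=\pm1$, and let $T_0$ be a M\"obius transformation with $|DT_0-I|\leq\theta$ in $B_{2\ell}$. There are $\kappa\in\{1-2\theta,1+2\theta\}$ and a coupling $(\omega,\omega')$ of two copies of the medium with the following property. Let $T=\kappa T_0$ and $J=|\det DT|^{1/n}$. If $w'$ is a supersolution ($s=1$) or a subsolution ($s=-1$) for $\omega'$ in $T(B_\ell)$, then
$$w=(1-sC\theta)\,J^{\frac{n-2}2}\,w'\circ T$$
is one for $\omega$ in $B_\ell$. The choice between the two values of $\kappa$ depends only on $s$ and $q$.
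\end{lemma}
{\bf Proof:} Let $T\omega$ be the image of the points of $\omega$ in $B_{2\ell}$, with their marks unchanged. It is a Poisson process in $T(B_{2\ell})$ with intensity $\lambda J^{-n}\circ T^{-1}$. In $B_{2\ell}$ we have $|T(y)-T(x)-(y-x)|\leq4\theta|y-x|$. So, for $x\in B_\ell$, only the points of $\omega$ in $B_2(x)$ affect $Q(T(x),T\omega)$, and their relative positions move by at most $8\theta$. By Assumption {\bf 2},
$$|Q(T(x),T\omega)-Q(x,\omega)|\leq C\theta .$$
For $\kappa=1-2\theta$ we have $J\leq1$, and by thinning we obtain a process $\omega'\subset T\omega$ of intensity $\lambda$. For $\kappa=1+2\theta$ we have $J\geq1$, and by adding independent points we obtain such a process with $\omega'\supset T\omega$. We complete $\omega'$ independently outside $T(B_{2\ell})$. Since $q$ is monotone, one of the two choices gives
\begin{equation}\label{eq:coupl}
s\,Q(T(x),\omega')\leq s\,Q(x,\omega)+C\theta\quad\mbox{ for all }x\in B_\ell .
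\end{equation}
Finally, the Kelvin transform satisfies $\Delta\big(J^{\frac{n-2}2}\vphi\circ T\big)=J^{\frac{n+2}2}(\Delta\vphi)\circ T$. At a zero of $\vphi$, it multiplies the length of the gradient by $J^{n/2}=1+O(\theta)$. So the test functions that touch $w$ correspond to those that touch $w'$, and (\ref{eq:coupl}) gives the result.\qed

\noindent{\bf Continuity of the slopes:} Let $|\nu-e|\leq\theta$, and take for $T_0$ a rotation that maps $\nu$ to $e$. If $w'$ satisfies (\ref{eq:flat}) in $B_{2\ell}$ with $p=\alpha e$, then $w$ satisfies it in $B_\ell$ with $3\eta$ in place of $\eta$ and with $p=\alpha'\nu$. Here $\alpha'=(1+O(\theta))\alpha$ does not depend on $\ell$ or $\eta$. So $\alpha e\in\mathcal A^\pm$ implies $\alpha'\nu\in\mathcal A^\pm$. It follows that $Q^*$ and $Q_*$ are Lipschitz.\qed

\noindent{\bf Proof of (\ref{eq:aux}) for $\Dent$ and $\Bump$:} By the definition of the slopes, there is $\alpha e\in\mathcal A^{s}$ with $s(\alpha-\beta)>0$. Consider the M\"obius transformations
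$$S(x)=\frac{x+s\theta|x|^2e}{1+2s\theta x_n+\theta^2|x|^2}-\frac{s\theta}{12}\,e,\qquad T_0(x)=\ell\, S(x/\ell).$$
In $B_2$ we have $DS=I+O(\theta)$ and
$$\psi(x):=S(x)\cdot e=x_n+s\big(\theta|x|^2-2\theta x_n^2-\theta/12\big)+O(\theta^2).$$
So the functions $\psi\pm3\theta^2$ are profiles of height $\theta/12$. We apply Lemma \ref{lem:conf} with $C\theta$ in place of $\theta$. If $\omega'\in F^s(\alpha e,2\ell,\alpha\theta^2)$, we obtain a super- or subsolution $w$ for $\omega$ in $B_\ell$ with
$$(1-C\theta)\,\alpha\ell\,\big(\psi(x/\ell)-3\theta^2\big)_+\leq w(x)\leq(1+C\theta)\,\alpha\ell\,\big(\psi(x/\ell)+3\theta^2\big)_+ .$$
If $\theta$ is small compared with $|\alpha/\beta-1|$, Lemma \ref{lem:prof} shows that $w$ realizes $\X(0,e,\beta,\ell,\theta/32)$. The probability of this event is thus at least that of $F^s(\alpha e,2\ell,\alpha\theta^2)$, whose upper limit is~$1$.\qed

\subsection{Beyond the critical slopes}
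We now prove (\ref{eq:aux}) for $\X=\Adv$ and $\X=\Rec$. We write $(F,\mathcal A)=(F^+,\mathcal A^+)$ in the first case and $(F,\mathcal A)=(F^-,\mathcal A^-)$ in the second. For $p\notin\mathcal A$, the definition says only that flat solutions are absent with some positive probability. The task is to turn this into a probability close to one.
\medskip

\noindent{\bf Step 1: Flatness at many scales is unlikely.} Let $p\notin\mathcal A$, $p\neq0$. There are $\eta_p>0$ and $\sigma<1$ such that $\PP(F(p,\ell,\eta_p))\leq\sigma$ for all large $\ell$. Choose $N$ with $\sigma^N\leq2^{-n-1}$ and a unit vector $e'\perp p$. Set
$$r_i=2^{-i},\qquad\rho_i=\frac{r_i}{10N},\qquad\eta_p'=\frac{\eta_p}{20N}.$$
For $z\in\RR^n$, consider the balls of radius $\rho_i$ centered at the points
$$z+\Big(\frac12+\frac{2m-1}{4N}\Big)r_i\,e',\qquad1\leq m\leq N,\quad i\geq1 .$$
Their closures are disjoint, and those of radius $\rho_i$ lie in $B_{r_i-\rho_i}(z)$.

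For $k\geq k_0\geq2$, fix a set of at most $C_p2^{nk}$ points such that every point of $B_{1/2}$ is within $\rho_k\min(1,\eta_p/(2|p|))$ of one of them. Let $Z_L(p,k_0,k)$ be the event that, for one of these points $z$, the translate of $F(p,L\rho_i,\eta_p)$ occurs in each of the above balls dilated by $L$, for all $k_0\leq i\leq k$. For $L$ large, these $N(k-k_0+1)$ events are independent. Hence
\begin{equation}\label{eq:count}
\limsup_{L\to\infty}\PP\big(Z_L(p,k_0,k)\big)\leq C_p\,2^{nk}\,2^{-(n+1)(k-k_0)}\longrightarrow0\quad\mbox{ as }k\to\infty .
\end{equation}

We note that $Z_L(p,k_0,k)$ occurs as soon as there is $x_0\in B_{1/2}$ such that, for each $k_0\leq i\leq k$, some supersolution (respectively subsolution) of (\ref{eq:1}) with $\eps=1/L$ satisfies
\begin{equation}\label{eq:many}
\big(p\cdot(x-x_0)-\eta_p'r_i\big)_+\leq w\leq\big(p\cdot(x-x_0)+\eta_p'r_i\big)_+\quad\mbox{ in }B_{r_i}(x_0).
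\end{equation}
Indeed, take $z$ closest to $x_0$. Then $\eta_p'r_i$ and $|p\cdot(z-x_0)|$ are both at most $\eta_p\rho_i/2$.
\medskip

\noindent{\bf Step 2: Choice of a sequence of media.} The set $\mathcal O_\X$ is open. We fix $\theta$ so small that the functions $\Phi_t$ of (\ref{eq:Phi}), with $\ell=1$, satisfy $\na\Phi_t\in\mathcal O_\X$ in $\oB_1$, and we let $\eta=\theta/32$. Suppose that $\X(0,e,\beta,L,\eta)$ fails with probability at least $c>0$ for arbitrarily large $L$.

The balls $B_{\eta_p'/2}(p)$, with $p\notin\mathcal A\cup\{0\}$, cover the complement of $\mathcal A\cup\{0\}$. We keep a countable subcover. We enumerate the pairs $(p,k_0)$, with $p$ a center from this subcover, by an index $h\geq1$. By (\ref{eq:count}) we can choose $k=k(h)$ so that the event $Z_L^h=Z_L(p,k_0,k)$ has probability at most $c\,2^{-h-1}$ for large $L$. Hence there are $L_j\to\infty$ and media $\omega_j$ such that
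\begin{equation}\label{eq:omj}
\X(0,e,\beta,L_j,\eta)\mbox{ fails for }\omega_j,\qquad\omega_j\notin Z^h_{L_j}\ \mbox{ for all }h\leq j .
\end{equation}
The rest of the argument is deterministic. It concerns (\ref{eq:1}) in $B_1$ with $\omega=\omega_j$ and $\eps=1/L_j$.
\medskip

\noindent{\bf Step 3: A flat point, in the case of $\Adv$.} Let $u_j$ be the smallest supersolution above $\beta(x_n-\eta)_+$. By (\ref{eq:omj}) it has a zero in $B_\eta$. So (\ref{eq:lip}) and Gronwall's lemma bound $u_j$ and $\na u_j$ locally in $B_1$. Along a subsequence, $u_j$ converges to a locally Lipschitz function $u\geq\beta(x_n-\eta)_+$, which is harmonic where positive and has a zero in $\oB_\eta$.

By Lemma \ref{lem:prof}, there is a first $t$ for which $\Phi_t$ touches $u$ from below in $\oB_{3/4}$, and it does so at a point $x_0\in B_{1/2}$. Since $\Delta\Phi_t>0$, we have $u(x_0)=0$. Let $\nu$ be the direction of $\na\Phi_t(x_0)$. Lemma \ref{lem:lin} (i) gives
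$$u(x_0+\xi)=\tilde p\cdot\xi+o(|\xi|)\quad\mbox{ for }\xi\cdot\nu\geq0,$$
where $\tilde p=\alpha\nu$ and $\alpha\geq|\na\Phi_t(x_0)|>Q^*(\nu)$. In particular $\tilde p\notin\mathcal A$.

Let $\eta'>0$. If $r$ is small, and $j$ is large depending on $r$, we have $|u_j(x_0+\xi)-\tilde p\cdot\xi|<a\eta'r/\alpha$ for $|\xi|\leq r$ and $\xi\cdot\nu\geq0$. We keep $u_j$ in this half ball. In the other half we replace it by its minimum with the supersolution $\frac a\alpha(\tilde p\cdot\xi+\eta'r)_+$, which changes nothing near $\{\xi\cdot\nu=0\}$. We obtain a supersolution $w$ with
\begin{equation}\label{eq:flatpt}
(\tilde p\cdot\xi-\eta'r)_+\leq w(x_0+\xi)\leq(\tilde p\cdot\xi+\eta'r)_+\quad\mbox{ for }|\xi|<r .
\end{equation}

\noindent{\bf Step 4: A flat point, in the case of $\Rec$.} Let $u_j$ be the largest subsolution below $\beta(x_n+\eta)_+$. Its support meets $B_\eta$. By (\ref{eq:lip}) we may assume that $u_j\to u$ as before, and we let $E=\limsup\supp u_j$.

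By Lemma \ref{lem:prof}, there is a first $t$ for which $\Phi_t$ touches $u$ from above on $E\cap\oB_{3/4}$, at a point $x_0\in E\cap B_{1/2}$. Again $u(x_0)=0$. With $\nu$ as above, Lemma \ref{lem:lin} (ii) gives $u(x_0+\xi)=\alpha(\xi\cdot\nu)_++o(|\xi|)$, where $\alpha\leq|\na\Phi_t(x_0)|<Q_*(\nu)$. Since $\Phi_t\geq0$ on $E\cap\oB_{3/4}$, we also have
\begin{equation}\label{eq:supp}
\supp u_j\cap B_r(x_0)\subset\{(x-x_0)\cdot\nu\geq-Cr^2\}
\end{equation}
for $r$ small and $j$ large.

If $\alpha=0$, then for one small $r$ and all large $j$ we have $u_j\leq\frac a2\big((x-x_0)\cdot\nu+\eta r\big)_+$ in $B_r(x_0)$. By (\ref{eq:sure}), $u_j$ then vanishes in $B_{\eta r}(x_0)$, which contradicts $x_0\in E$. So $\tilde p=\alpha\nu$ is nonzero and does not belong to $\mathcal A$. The expansion of $u$ and (\ref{eq:supp}) show that, for any $\eta'>0$, the subsolution $w=u_j$ satisfies (\ref{eq:flatpt}) when $r$ is small and $j$ is large depending on $r$.
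\medskip

\noindent{\bf Step 5: Conclusion.} In both cases, take $p$ from the countable subcover with $|\tilde p-p|<\eta_p'/2$. Choose $k_0$ so that (\ref{eq:flatpt}) is available with $\eta'=\eta_p'/2$ for all $r\leq2^{-k_0}$, and let $h$ be the index of $(p,k_0)$. For all large $j$, (\ref{eq:many}) holds at the finitely many scales $k_0\leq i\leq k(h)$. So $\omega_j\in Z^h_{L_j}$, which contradicts (\ref{eq:omj}). Proposition \ref{prop:aux} is proved.\qed

\section{Proof of Proposition \ref{prop:1}}\label{sec:ren}
It remains to pass from one good scale to an almost sure statement at all large scales. Unless we say otherwise, the constants in this section depend only on $n$.

\begin{proposition}\label{prop:fs}
Given $\X$, $\beta>0$ and $0<\eta<1/4$, there is $\pi_*>0$ with the following property. Assume that $\PP(\X(0,e,\beta,\ell_0,\eta))\geq1-\pi_*$ for some $\ell_0\geq1$, and let
$$\mathcal N=\{p\neq0\,;\ |\hat p-e|<\eta/8,\ \ s|p|<s(1-s\eta)\beta\}.$$
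Then almost surely, for each compact set $\mathcal K\subset\mathcal N$ and each $M$, (\ref{eq:cover}) holds for all small $\eps$. For $\Dent$ and $\Bump$, the constant $\pi_*$ depends only on $n$ and $\eta$.
\end{proposition}

\noindent{\bf Proof of Proposition \ref{prop:1}:} Let $p\in\mathcal O_\X$ and $e=\hat p$. Choose $\beta$ with $\beta e\in\mathcal O_\X$ and $s|p|<s\beta$. Take $\eta$ from Proposition \ref{prop:aux}, and decrease it so that $p\in\mathcal N$. By (\ref{eq:aux}), the hypothesis of Proposition \ref{prop:fs} holds for some $\ell_0$. Countably many of the resulting open sets $\mathcal N$ cover $\mathcal O_\X$, and any compact subset of $\mathcal O_\X$ is a finite union of compact subsets of these.\qed

\noindent{\bf Proof of Theorem \ref{thm:2}:} With probability at least $1-\lambda|B_2|$ there is no point in $B_2$, and then $Q=q_0$ in $B_1$. In that case $(1-sC\theta)q_0(\psi_{\theta/16})_+$ is a supersolution ($s=1$) or a subsolution ($s=-1$) in $B_1$. By Lemma \ref{lem:prof}, it realizes $\Dent$ or $\Bump$ with $\ell=1$, $\eta=\theta/32$ and $\beta=(1-sC'\theta)q_0$.

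If $\lambda|B_2|\leq\pi_*(n,\eta)$, Proposition \ref{prop:fs} applies. We use it for $\vphi=p\cdot x$ with $p=(1-2s\eta)\beta e$. Lemma \ref{lem:glue} shows that, for each $\eta'>0$, almost surely $F^s(p,\ell,\eta')$ holds for all large $\ell$. So $p\in\mathcal A^s$, and it suffices to take $\theta$ small compared with $\delta$.\qed

To prove Proposition \ref{prop:fs}, we discretize the positions and the directions. Let $\mathcal G(\ell,\eta)$ be the set of pairs $(y,\nu)$ with $y\in\frac{\eta\ell}{10n}\ZZ^n$ and $\nu$ in a fixed $\eta/10$-net of the sphere with at most $C\eta^{1-n}$ elements. Suppose that
\begin{equation}\label{eq:taylor}
\vphi(x)=0,\qquad p=\na\vphi(x)\neq0,\qquad4\ell\,|D^2\vphi|\leq\eta|p|\ \mbox{ in }B_{2\ell}(x).
\end{equation}
Take $(y,\nu)\in\mathcal G(\ell,\eta)$ with $|y-x|\leq\eta\ell/10$ and $|\nu-\hat p|\leq\eta/10$. Taylor's formula gives
$$\big|\vphi(\xi)/|p|-(\xi-y)\cdot\nu\big|\leq\eta\ell\quad\mbox{ for }\xi\in B_\ell(y).$$
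So $x$ is covered at scale $\ell$ as soon as $\X(y,\nu,\beta,\ell,\eta)$ holds with $s|p|\leq s\beta$.

The next lemma says that a single cluster of failures does no harm at the next scale.

\begin{lemma}\label{lem:step}
There are constants $C_1$ and $\theta_*$ with the following property. Let $\theta\leq\theta_*$, and define $r$ by $(2r)^{\theta^2}=\frac1{10}\min(a/\beta,\beta/b)$. Let $L=N\ell$, where
$$N=C_1\theta^{-2}\eta^{-1}\ \mbox{ for $\Dent$ and $\Bump$},\qquad N=C_1r^{-3}\eta^{-1}\ \mbox{ for $\Adv$ and $\Rec$}.$$
Call $y\in B_{2L}$ bad if $\X(y,\nu,\beta,\ell,\eta)$ fails for some $(y,\nu)\in\mathcal G(\ell,\eta)$ with $|\nu-e|\leq C_1\theta+\eta/10$. If no two bad points are more than $4\ell$ apart, then $\X(0,e,(1-sC_1\theta)\beta,L,\theta/32)$ holds.
\end{lemma}
{\bf Proof:} Choose $z\in B_2$ such that all the bad points lie in $\oB_{4\ell}(Lz)$. We set $\beta_1=(1-sC\theta)\beta$, with $C$ large but much smaller than $C_1$.
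\medskip

\noindent{\bf Step 1: $\Dent$ and $\Bump$.} Here we can go around the bad points. The zero sets of $\psi_{\theta/16}$ and $\psi_{\theta/10}$ in $\oB_1$ are at distance at least $\theta/60>10/N$ from each other. So one of them, say that of $\psi_t$, is at distance more than $5/N$ from $z$. The function $\Phi=\beta_1L\psi_t(\cdot/L)$ satisfies (\ref{eq:taylor}) and $s|\na\Phi|\leq s\beta$ at its zeros in $\oB_L$, and its gradient makes an angle $O(\theta)$ with $e$. These zeros are therefore covered. Lemma \ref{lem:glue} gives a super- or subsolution $w$ in $B_L$ with
$$\beta_1L\big(\psi_t(\cdot/L)-\theta^2\big)_+\leq w\leq\beta_1L\big(\psi_t(\cdot/L)+\theta^2\big)_+ ,$$
and Lemma \ref{lem:prof} gives the conclusion.
\medskip

\noindent{\bf Step 2: A modified profile.} For $\Adv$ and $\Rec$, the test function has to slide across the bad points. We give it a very flat conical tip there, so that its slope leaves the interval $[a,b]$.

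For $-\theta\leq t\leq\theta/16$, let $z_t$ be the zero of $\psi_t$ with $z_t'=z'$ and $|z_t\cdot e|\leq1$. It is unique and depends continuously on $t$. With $\gamma=\theta^2$ and $c=8n+40$, set
$$\rho(x)=\big(|x-z_t|^2+r^2\big)^{1/2},\qquad\vphi_t=\rho^{s\gamma}\,(\psi_t-sc\gamma\rho).$$
In $\oB_1$ we have $r\leq\rho\leq5$, $|\psi_t|\leq2\rho$ and $|\na\psi_t|\leq2$. The function $\vphi_t$ has the following properties there.

\begin{enumerate}
\item[(a)] It is a profile of height $t$. Indeed $\rho\,|\rho^{s\gamma}-1|\leq C\gamma$, so $|\vphi_t-\psi_t|\leq C\theta^2$.

\item[(b)] We have $s\Delta\vphi_t<0$. To see this, we use the formula
$$\Delta\rho^\kappa=\kappa\rho^{\kappa-2}\big(n+(\kappa-2)|x-z_t|^2/\rho^2\big).$$
It gives $|\Delta\rho^{s\gamma}|\leq(n+3)\gamma\rho^{s\gamma-2}$ and, since $n\geq2$, $\Delta\rho^{1+s\gamma}\geq\frac14\rho^{s\gamma-1}$. Also $|\na\rho^{s\gamma}|\leq\gamma\rho^{s\gamma-1}$. Hence
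$$s\Delta\vphi_t\leq-2\theta\rho^{s\gamma}+\big(2(n+3)+4-c/4\big)\gamma\rho^{s\gamma-1}<0 .$$

\item[(c)] We have $|D^2\vphi_t|\leq Cr^{-2}$, and $\na\vphi_t=\rho^{s\gamma}(e+O(\theta))$ on $\{\vphi_t=0\}$. In particular $|\na\vphi_t|\geq r/2$ and $s\beta_1|\na\vphi_t|\leq s\beta$ on this set.

\item[(d)] If $\vphi_t(x)=0$ and $|x-z|\leq5/N$, then $\rho(x)\leq2r$. Indeed $|\psi_t(x)-\psi_t(z_t)|=c\gamma\rho$ and $|x'-z_t'|\leq5/N$. Since $\na\psi_t=e+O(\theta)$, this gives $\rho\leq r+|x-z_t|\leq r+15/N+2c\gamma\rho$.
\end{enumerate}

\noindent{\bf Step 3: $\Adv$ and $\Rec$.} Let $\Phi_t=\beta_1L\vphi_t(\cdot/L)$, and let $x\in B_{L/2}$ be a zero of $\Phi_t$. If $|x-Lz|>5\ell$, then $x$ is covered, by (c) and the remark following (\ref{eq:taylor}). Otherwise (c), (d) and the choice of $r$ give
$$|\na\Phi_t(x)|\leq2\beta(2r)^\gamma<a\ \mbox{ if }s=1,\qquad|\na\Phi_t(x)|\geq\tfrac12\beta(2r)^{-\gamma}>b\ \mbox{ if }s=-1 .$$
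Now let $u$ be a sub- or supersolution that satisfies the hypothesis of $\X(0,e,(1-sC_1\theta)\beta,L,\theta/32)$. By (a), (b) and Lemma \ref{lem:prof} (i), Lemma \ref{lem:slide} applies in $B_{L/2}\subset B_{3L/4}$. At $t=\theta/16$, Lemma \ref{lem:prof} (ii) shows that $u$ vanishes ($s=1$) or is positive ($s=-1$) in $B_{\theta L/32}$.\qed

\noindent{\bf Proof of Proposition \ref{prop:fs}:} Let $\theta_k=c_0\eta/(k+1)^2$ with $c_0$ small. Starting from $\beta_0=\beta$ and $\eta_0=\delta_0=\eta/2$, we define
$$\beta_{k+1}=(1-sC_1\theta_k)\beta_k,\qquad\eta_{k+1}=\theta_k/32,\qquad\delta_{k+1}=\delta_k-C_1\theta_k-\eta_k/10 .$$
We set $\ell_{k+1}=N_k\ell_k$, where $N_k$ is given by Lemma \ref{lem:step} for $(\theta_k,\eta_k,\beta_k)$. For $c_0$ small we have $\delta_k\geq\eta/4$ and $|\beta_k-\beta|\leq\eta\beta$ for all $k$. Moreover
$$N_k\eta_k\to\infty,\qquad\log(N_k/\eta_k)\leq C_*(k+1)^4 .$$
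Here and below, $C_*$ depends on $n$ and $\eta$, and for $\Adv$ and $\Rec$ also on $a$, $b$ and $\beta$.

Let $\pi_k$ be the supremum, over $|\nu-e|\leq\delta_k$, of the probability that $\X(0,\nu,\beta_k,\ell_k,\eta_k)$ fails. By (\ref{eq:dir}), $\pi_0\leq\pi_*$. A property in $B_{\ell_k}(y)$ depends only on the points of $\omega$ in $B_{\ell_k+1}(y)$. So two such properties are independent if their centers are more than $4\ell_k$ apart. The number $M_k$ of pairs in $\mathcal G(\ell_k,\eta_k)$ with $|y|\leq\ell_{k+3}$ satisfies $\log M_k\leq C_*(k+1)^4$. By Lemma \ref{lem:step} and stationarity, $\pi_{k+1}\leq(M_k\pi_k)^2$, and therefore
$$2^{-k}\log\pi_k\leq\log\pi_*+C_*\sum_{j\geq0}2^{-j}(j+1)^4 .$$
We choose $\pi_*$ so that the right hand side equals $-1$. Then $\sum_kM_k\pi_k<\infty$. By the Borel--Cantelli lemma, almost surely and for all large $k$, the property $\X(y,\nu,\beta_k,\ell_k,\eta_k)$ holds for all $(y,\nu)\in\mathcal G(\ell_k,\eta_k)$ with $|y|\leq\ell_{k+3}$ and $|\nu-e|\leq\eta/4$.

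Given $\eps$, choose $k$ with $\ell_{k+1}\leq1/\eps<\ell_{k+2}$. As $\eps\to0$, we have $\eps\ell_k/\eta_k\to0$ and $\eps\ell_{k+3}\to\infty$. Let $x$ and $\vphi$ be as in (\ref{eq:cover}), with $\mathcal K\subset\mathcal N$ compact. If $\eps$ is small, depending on $\mathcal K$, $M$ and $\omega$, the function $\eps^{-1}\vphi(\eps\,\cdot)$ satisfies (\ref{eq:taylor}) at $x/\eps$ with $(\ell,\eta)=(\ell_k,\eta_k)$. The corresponding pair $(y,\nu)$ is among those above, and $s|\na\vphi(x)|\leq s\beta_k$. Scaling back, we find that $x$ is covered at scale $\eps\ell_k\leq1/M$.\qed

\appendix
\section{Proof of Lemma \ref{lem:obs}}
Let $u\geq0$ be harmonic in the open set $\{u>0\}$. When $u(x)>0$, we write $d=\dist(x,\{u=0\})$. By the interior gradient estimate, the continuity of $u$ and (\ref{eq:lip}) follow from
\begin{equation}\label{eq:growth}
u(x)\leq C(b+M)\,d\quad\mbox{ whenever }\oB_{2d}(x)\subset U .
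\end{equation}
For $d\leq R\leq2d$ we use the barrier
$$h_R(y)=c\,u(x)\big((R/|y-x|)^n-1\big),$$
which satisfies $\Delta h_R>0$. By Harnack's inequality, we can fix $c=c(n)$ so that $h_R<u$ on $\pa B_{d/2}(x)$.
\medskip

\noindent(i) Suppose first that $u$ is any supersolution that is harmonic where positive. Then $h_d\leq u$ outside $B_{d/2}(x)$, with equality at a zero of $u$ on $\pa B_d(x)$. Hence $cn\,u(x)/d\leq b$, which is (\ref{eq:growth}).

Given a supersolution $w\geq g$, let $\tilde w$ be its greatest harmonic minorant in $\{w>0\}$, extended by zero. Then $g\leq\tilde w\leq w$, so $\tilde w$ is continuous. It is a supersolution, since a function that touches it from below at a zero of $w$ also touches $w$.

Taking minima and applying this operation, we obtain a decreasing sequence of supersolutions above $g$, harmonic where positive, which converges on a countable dense set to the infimum of all the supersolutions above $g$. By (\ref{eq:lip}) it converges locally uniformly. Its limit $u$ is the smallest supersolution above $g$.

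Suppose now that $g$ is a subsolution. Let $\vphi$ touch $u$ from above on $\supp u$ at $x_0$, with $\Delta\vphi(x_0)<0$. Then $u(x_0)=0$. Assume that $|\na\vphi(x_0)|<Q(x_0/\eps)$. Then $x_0\notin\supp g$, for otherwise $\vphi$ would also touch $g$. In a small ball, and for small $\gamma>0$, we may therefore replace $u$ by $\min\big(u,(\vphi+|x-x_0|^4-\gamma)_+\big)$. The result is a supersolution above $g$ that vanishes near $x_0$, which is a contradiction.
\medskip

\noindent(ii) Let $u$ be the supremum of the family $\mathcal S$ of subsolutions below $g$. It is lower semicontinuous, and $\mathcal S$ is stable under taking maxima. If $B\Subset\{u>0\}$ is a ball, some member of $\mathcal S$ is positive on $\oB$, and the harmonic lifting in $B$ of any such member belongs to $\mathcal S$. By Perron's argument, $u$ is harmonic in $B$.

If $g$ has a zero in $\oB_{2d}(x)$, then $u(x)\leq g(x)\leq2Md$. Otherwise, suppose that $cn\,u(x)/(2d)\geq b$. Then $(h_{2d})_+$ is a subsolution outside $\oB_{d/2}(x)$, and it lies below $g$ there by the maximum principle. Take $w\in\mathcal S$ with $w>h_{2d}$ on $\pa B_{d/2}(x)$, and replace it by $\max(w,h_{2d})$ outside $B_{d/2}(x)$. The result belongs to $\mathcal S$ and is positive at a zero of $u$, which is absurd. This proves (\ref{eq:growth}).

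So $u$ is continuous. By Dini's theorem, it is the locally uniform limit of an increasing sequence $w_j\in\mathcal S$. Since $\limsup\supp w_j=\supp u$, it is a subsolution.\qed

\section{Proof of Lemma \ref{lem:lin}}
Let $D=B$ in case (i) and $D=\RR^n\setminus\oB$ in case (ii). Let $h$ be the function that is radial about the center of $B$, harmonic away from it, zero on $\pa B$, and has $\na h(0)=\nu$. For small $r$, let $\alpha_r$ be the infimum (case (i)) or the supremum (case (ii)) of $u/h$ in $D\cap B_r$. It is monotone in $r$, and bounded because $u$ is Lipschitz. So it has a limit $\alpha$ as $r\to0$. In both cases, $v_r=|u-\alpha_rh|$ is superharmonic in $D\cap B_r$.

Suppose that $|u(x_k)-\alpha\,x_k\cdot\nu|\geq c|x_k|$ for some $x_k\to0$ with $x_k\cdot\nu\geq0$, and let $r=3|x_k|$. Since $u$ is Lipschitz, for large $k$ we have $v_r\geq c'r$ in a ball of radius $c'r$ that lies at distance at least $c'r$ from the boundary of $D\cap B_r$. Hopf's lemma, applied after scaling, gives $v_r\geq c''h$ in $D\cap B_{r/2}$, with $c''>0$ independent of $k$. So $|\alpha_{r/2}-\alpha_r|\geq c''$, which is impossible. This proves the expansion in $\{x\cdot\nu\geq0\}$. In case (ii) we also have $u(x)\leq C\dist(x,B)=O(|x|^2)$ in $\{x\cdot\nu<0\}$.\qed

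\end{document}
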